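\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}{Definition}
\newtheorem*{namedthm}{\thmlabel}
\newcommand{\thmlabel}{}
\newenvironment{named}[1]{\renewcommand{\thmlabel}{#1}\begin{namedthm}}{\end{namedthm}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\DeclareMathOperator{\area}{area}

\title{Can you hear the shape of a pinball table without keeping time?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Give each obstacle of a billiard table its own note, and record the order in which a ball plays the notes, forgetting all times. We prove that the resulting words determine, up to similarity, every planar Sinai table with infinite horizon, every rectangle with convex bumpers, and every polygon with concave sides that has an irrational angle. The reason is that the list of words which can be played already determines how often a random ball plays each of them.
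\end{abstract}

\maketitle

\section{Introduction}
Kac's question \cite{Kac} has a variant in which the listener is given very little. Attach a note to each side of a billiard table, let a ball run, and write down the notes in the order in which they sound, with no record of the time between them. Duchin, Erlandsson, Leininger and Sadanand \cite{DELS} proved that these words determine a Euclidean polygon up to similarity, unless it is right-angled. See also \cite{CCDLO}, and \cite{ELS} for hyperbolic polygons. However, a polygon depends on finitely many numbers, while a curved table depends on arbitrary functions. For curved dispersing tables, the closest results in the literature use lengths. De Simoi, Kaloshin and Leguil \cite{DKL} recover certain symmetric analytic open billiards from their marked length spectrum. Finamore and Leguil \cite{FL} recover a Sinai table with finite horizon from an enriched marked length spectrum, which also records paths that glide along the obstacles. They ask \cite[Question 1]{FL} whether the words alone determine a Sinai table. In this paper we prove that the words do suffice for three infinite-dimensional families of curved tables.

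An {\em obstacle} is a compact convex subset of the plane whose boundary is $C^3$ and has positive curvature. Our tables are the following.
\begin{itemize}
\item A {\em Sinai table} is the complement of a family of disjoint obstacles consisting of $k$ orbits under a lattice. Choosing a basis of the lattice, we label the obstacles by $\{1,\dots,k\}\times\Z^2$. A {\em corridor} is a maximal open strip which meets no obstacle, and the table has {\em infinite horizon} if it has a corridor. The basic example is a disc repeated along the square lattice.
\item A {\em pinball table} is a rectangle from whose interior finitely many disjoint obstacles, at least one, have been removed. The obstacles are labeled and so are the sides, in cyclic order.
\item A {\em curved polygon} is a closed topological disc bounded by cyclically labeled sides which meet at interior angles in $(0,\pi)$. Each side is an arc of the boundary of an obstacle, and bulges into the table.
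\end{itemize}

\begin{defi}
A {\em motif} is a finite word in the labels. It is {\em played} by a table if it lists the consecutive collisions of some piece of trajectory without tangencies and without corners. The {\em repertoire} of the table is the set of motifs that it plays.
\end{defi}

All similarities below are understood to preserve labels.

\begin{theorem}\label{thm sinai}
If a Sinai table $Q$ has infinite horizon, then every Sinai table with the same repertoire is similar to $Q$.
\end{theorem}

The two lattices are not assumed to agree. If they do, with the same basis, then the similarity is a translation. This answers the question of Finamore and Leguil for tables with infinite horizon.

All empty rectangles have the same repertoire. A single bumper changes this completely.

\begin{theorem}\label{thm pinball}
Two pinball tables with the same repertoire are similar.
\end{theorem}

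Our third result is a curved version of the theorem of \cite{DELS}.

\begin{theorem}\label{thm polygon}
If some angle of a curved polygon $Q$ is an irrational multiple of $\pi$, then every curved polygon with the same repertoire is similar to $Q$.
\end{theorem}

\begin{remark}
The repertoire of a Sinai table can be read off from a single trajectory without tangencies which is dense in phase space modulo the lattice. It can also be read off from the periodic orbits without tangencies on the quotient torus, since these are dense \cite{BSC1}. Finally, one may list the sequences of all trajectories, tangencies included, as in \cite{FL}. The played motifs are then those which occur in uncountably many sequences.
\end{remark}

The approach comes from work of Battista and Souto \cite{BS}, who listen to a random geodesic crossing a multicurve on a hyperbolic surface. They observe that an absolutely continuous correspondence between melodies forces all motifs to have the same frequencies, and they use Santal\'o's formula to turn frequencies into geometry. Their melodies come with times and with a probability measure. We have neither, so we have to find an absolutely continuous correspondence inside the bare repertoire. A corridor provides one because the length of a long flight is an integer which is visible in the labels. An irrational corner provides one because it hides an irrational rotation. The method needs one of these two features: we prove nothing about Sinai tables with finite horizon, or about curved polygons all of whose angles are rational.

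The paper is organized as follows. Section \ref{sec prelim} collects facts about dispersing billiards, and Section \ref{sec freq} introduces frequencies. In Section \ref{sec geometry} we show that two tables with equal frequencies are similar, provided that they agree about tangencies and about left and right. That argument adapts the averaging methods of Croke \cite{Croke} and Otal \cite{Otal}. Section \ref{sec ruler} is the core of the paper. There we use a corridor as a ruler, and obtain from it both the frequencies and the tangencies. Theorems \ref{thm sinai} and \ref{thm pinball} follow in Section \ref{sec sinai}, and Theorem \ref{thm polygon} is proved in Section \ref{sec polygon}.

\section{Preliminaries on dispersing billiards}\label{sec prelim}
In this section $Q$ is a Sinai table or a curved polygon. In the latter case we also refer to the sides as obstacles. We divide Sinai tables by the lattice whenever we speak of measure or area. Our general reference is \cite{CM}. We write $a\asymp b$ if $a/b$ lies between two positive constants.

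\subsection{Coordinates and fans}
Let $M$ be the space of unit vectors based on $\partial Q$ and pointing into $Q$, let $T$ be the collision map, and let $\tau$ be the length of the free flight. We use as coordinates the direction $\psi$ of the normal pointing into $Q$ and the angle $\varphi\in[-\frac\pi2,\frac\pi2]$ from the normal to the vector. The outgoing ray and the reversed incoming ray then have directions
$$\theta^+=\psi+\varphi\quad\text{and}\quad\theta^-=\psi-\varphi.$$
If $\kappa$ is the curvature, then $T$ preserves the area form $\omega=\kappa^{-1}\cos\varphi\,d\psi\,d\varphi$. Let $\mu$ be the associated probability measure. Santal\'o's formula reads
\begin{equation}\label{eq santalo}
\int_M\int_0^{\tau(x)}F(x,t)\,dt\,d\omega(x)=\int_Q\int_0^{2\pi}F(z,\theta)\,d\theta\,dz,
\end{equation}
where $(x,t)$ stands for the vector reached from $x$ after time $t$.

Let $S=\{|\varphi|=\frac\pi2\}$ be the set of tangential vectors. A point is {\em regular} if its whole trajectory has no tangency and meets no corner. The set $Z$ of points whose trajectory has at least two such accidents is countable.

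A {\em fan turning left} is an injective path in $M$ along which $\psi$ and $\theta^+$ are non-decreasing. Fans turning right are defined in the same way, and {\em backward fans} are defined using $\theta^-$. Neighboring rays of a fan do not cross. If a fan hits a single obstacle, then it is reflected into a fan turning the other way, and
\begin{equation}\label{eq expansion}
\left|\frac{d\theta^+(Tx)}{d\theta^+(x)}\right|=1+\frac{2\kappa(Tx)\,(\tau(x)+R)}{\cos\varphi(Tx)}.
\end{equation}
Here $R\ge0$ is the distance to the point, behind $x$, from which the rays seem to come. So fans open up exponentially until they are cut by a tangency or a corner. Reflected fans are the {\em unstable curves} of \cite{CM}, and their time reversals are the {\em stable curves}. On a Sinai table, $R$ is bounded along unstable curves and their length is comparable to the variation of $\theta^+$.

Since $\theta^++\theta^-=2\psi$, any straight segment in the coordinates $(\psi,\varphi)$ is a fan or a backward fan.

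\subsection{Codes}
The {\em melody} of a regular point $x$ is the sequence $(a_i)_{i\in\Z}$ of labels of the obstacles carrying the points $T^ix$. A {\em code} of an arbitrary point $x$ is a letterwise limit of melodies of regular points tending to $x$. Its part with $i\ge1$ is a {\em future code}. As long as the trajectory of $x$ does not reach a corner, a code lists all of its transversal collisions and some of its tangencies. A one-sided or two-sided sequence is {\em admissible} if all its finite subwords are played.

If the two extreme rays of a fan of opening less than $\pi$ hit an obstacle, then by convexity so do all its rays, as long as we ignore the other obstacles. Together with \eqref{eq expansion}, this gives the familiar fact that there are $C>0$ and $\vartheta<1$ such that
\begin{equation}\label{eq cylinders}
d(x,y)\le C\vartheta^n\quad\text{if $x$ and $y$ have codes which agree for }|i|\le n.
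\end{equation}
Hence every two-sided admissible sequence $\ba$ is a code of exactly one point $p(\ba)$, and the map $p$ is continuous.

\begin{lemma}\label{lem interpolation}
For every Sinai table there is $\epsilon_0>0$ with the following property. If two distinct points $x,y$ at distance less than $\epsilon_0$ have a common future code $u$, then they are joined by a backward fan all of whose points have $u$ as a future code.
\end{lemma}
\begin{proof}
Take regular points $x_n\to x$ and $y_n\to y$ whose futures begin with the first $n$ letters of $u$, and fix $i\ge1$. If $T^ix_n$ and $T^iy_n$ were joined by a forward fan for infinitely many $n$, then \eqref{eq expansion} would force $x=y$. So they are joined by a backward fan for large $n$. Follow this fan back to time $0$, ignoring all obstacles other than those prescribed by $u$.

The width of the resulting beam grows in backward time, and it is $O(\epsilon_0)$ at time $0$. If $\epsilon_0$ is small, then the beam is everywhere too narrow to contain an obstacle. Its two edges are unobstructed, so the whole beam is unobstructed. Thus $x_n$ and $y_n$ are joined by a backward fan of points whose futures begin with the first $i$ letters of $u$. Let $i\to\infty$ and take a limit of these monotone paths.
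\end{proof}

\subsection{Left and right}
Call the boundary components of the universal cover of a Sinai table its {\em walls}. The walls of a curved polygon are its sides. Seen from one wall, the other walls are linearly ordered from right to left. For regular points $x,y$ on the same wall, consider the first $i\ge0$ such that $T^{i+1}x$ and $T^{i+1}y$ lie on different walls. We write $x<_+y$ if the wall of $T^{i+1}y$ is the left one and $i$ is even, or if it is the right one and $i$ is odd. Applying this to the reversed trajectories defines $x<_-y$.

\begin{lemma}\label{lem order}
Let $x,y$ be regular points on the same wall. If a fan turning left leads from $x$ to $y$, then $x<_+y$. Moreover:
\begin{enumerate}
\item If $x<_+y$ and $x<_-y$, then $\psi(x)<\psi(y)$.
\item If $x<_+y$ and $y<_-x$, then $\theta^+(x)<\theta^+(y)$ and $\theta^-(y)<\theta^-(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
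Consider the first image of the fan whose rays do not all hit the same wall. It turns left or right according to the parity of the number of reflections, and the wall which it hits moves monotonically in that direction. This proves the first claim.

If $\psi(y)\le\psi(x)$, then $\theta^+(y)\le\theta^+(x)$ or $\theta^-(y)\le\theta^-(x)$. The first claim gives $y<_+x$ or $y<_-x$, and (1) follows. For (2), suppose that $\theta^+(y)\le\theta^+(x)$. If $\psi(y)\le\psi(x)$, then $y<_+x$. If $\psi(y)>\psi(x)$, then $\theta^-(y)>\theta^-(x)$ and so $x<_-y$. Both are excluded. The other inequality follows by reversing time.
\end{proof}

\subsection{Statistics of unstable curves}
A point is {\em random} if its forward orbit equidistributes with respect to $\mu$. We use the following known facts. Curves are assumed to have curvature bounded by a constant depending on the table, which is the case for all images of $S$.
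\begin{itemize}
\item[(S1)] The measure $\mu$ is ergodic. Almost every point has local stable and unstable manifolds, with tangent lines $E^s$ and $E^u$. Almost every point of any unstable curve is random.
\end{itemize}
For Sinai tables see \cite[Chapters 4--7]{CM}. For curved polygons see \cite{BSC2,Chernov}, together with \cite{DT}, where the expansion estimate assumed in these papers is proved.

The next three facts are needed only for Sinai tables. As usual, we cut $M$ into homogeneity strips, on the $l$-th of which $\cos\varphi\asymp l^{-2}$. The {\em components} of $T^mW$ are the smooth pieces obtained when we also cut along these strips at each step. Let $W$ be an unstable curve meeting at most two strips, endowed with normalized arc length.
\begin{itemize}
\item[(S2)] The map $T^m$ has uniformly bounded distortion on the preimage of each component. The proportion of $x\in W$ for which $T^mx$ is within $\delta$ of an end of its component is at most $C\delta(1+\vartheta^m/|W|)$. See \cite[Chapter 5]{CM}.
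\item[(S3)] There is $b_0$ such that, if $|W|\to0$ and $m\ge b_0\log(1/|W|)$, then the image under $T^m$ of the measure on $W$ converges weakly to $\mu$. See \cite[Chapter 7]{CM}.
\item[(S4)] Given an unstable curve $V$ and a stable curve, a smooth piece of some $T^sV$ crosses the stable curve. Indeed, forward images of the one and backward images of the other fully cross a common rectangle. See \cite{BSC2} and \cite[Chapter 7]{CM}.
\end{itemize}

We also need to know that, while a short curve equidistributes, it is only stretched by a polynomial amount.

\begin{lemma}\label{lem stretch}
For every $b$ there is $b'$ such that, if $|W|\to0$ and $m\le b\log(1/|W|)$, then the proportion of $W$ on which $T^m$ expands by more than $|W|^{-b'}$ tends to $0$.
\end{lemma}
\begin{proof}
There are finitely many corridors modulo the lattice. So, for each integer $n\ge1$, an unstable curve has a bounded number of smooth pieces whose flights have length in $[n-1,n]$. Such a flight ends with $\cos\varphi\le Cn^{-1/2}$ \cite[\S4.10]{CM}, that is in a strip with $l\ge cn^{1/4}$. By \eqref{eq expansion}, the expansion there is $\asymp nl^2$. Now
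$$\sum_{n\ge1}\ \sum_{l\ge cn^{1/4}}(nl^2)^{-6/7}\le C\sum_{n\ge1} n^{-29/28}<\infty.$$
By induction, the minimal expansions $D_V$ of $T^m$ over the components $V$ of $T^mW$ satisfy $\sum_VD_V^{-6/7}\le C^m$. The preimage of $V$ has length at most $C/D_V$. So the components with $D_V>D$ have preimages of total length at most $C^{m+1}D^{-1/7}$. Take $D\asymp|W|^{-b'}$ with $b'$ large.
\end{proof}

\section{Frequencies of motifs}\label{sec freq}
From now on $Q$ and $Q'$ are two Sinai tables, or two curved polygons, with the same repertoire. Objects associated to $Q'$ carry a prime. The two tables have the same admissible sequences, so for a regular point $x\in M$ with melody $\ba$ we can set
$$h(x)=p'(\ba).$$
This map commutes with time reversal. If the vector $(z,\theta)$ lies on the flight leaving $x$, we also set
$$\Theta(z,\theta)=\theta^+(h(x)).$$

The {\em frequency} $\ff(w)$ of a motif $w$ is the $\mu$-measure of the set of points whose melody reads $w$ from the $0$-th letter on, up to translation by the lattice. It is the asymptotic rate at which any random point plays $w$. Following \cite{BS}, we call $Q$ and $Q'$ {\em isomelodic} if $\ff=\ff'$. In that case $h$ is a measure preserving conjugacy between $(T,\mu)$ and $(T',\mu')$. The next lemma is our version of one direction of \cite[Theorem 1.1]{BS}.

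\begin{lemma}\label{lem ac}
Each of the following conditions implies that $Q$ and $Q'$ are isomelodic.
\begin{enumerate}
\item Some random point of $M$ has the same future as some random point of $M'$.
\item There is $C$ such that $\ff'(w)\le C\,\ff(w)$ for every motif $w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (1), both sets of frequencies are computed from the same sequence. In case (2), the frequencies define two shift invariant probability measures on sequences, taken modulo the lattice. The first one is ergodic and the second is absolutely continuous with respect to it. Hence they are equal.
\end{proof}

\section{From frequencies to geometry}\label{sec geometry}
Let $M^*$ be obtained from $M$ by removing the vectors based at corners, or those which run along the boundary of a corridor.

\begin{defi}
The tables $Q$ and $Q'$ are {\em in tune} if the following conditions hold, and also hold with the roles of the two tables exchanged.
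\begin{itemize}
\item[(T1)] The map $h$ sends regular points to regular points. It extends to a homeomorphism $M^*\to M'^*$ which preserves each of the sets $\{\varphi=\frac\pi2\}$ and $\{\varphi=-\frac\pi2\}$. The function $\Theta$ extends continuously to all $(z,\theta)$ such that $z\in Q$ is not a corner.
\item[(T2)] If a fan turning left avoids $Z$ and leads from a regular point $x$ to a regular point $y$, then $h(x)<_+h(y)$. Here both points are lifted to one wall along the image of the fan.
\end{itemize}
\end{defi}

The goal of this section is to prove:

\begin{prop}\label{prop rigidity}
If $Q$ and $Q'$ are isomelodic and in tune, then they are similar.
\end{prop}

Rescale $Q'$ so that the two tables have the same perimeter. Then $h$ sends $\omega$ to $\omega'$.

\begin{lemma}\label{lem monotone}
For every interior point $z$ of $Q$, the circle map $\Theta(z,\cdot)$ is non-decreasing and has degree one.
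\end{lemma}
\begin{proof}
By continuity we may assume that $z$ does not lie on the trajectory of any point of $Z$. Consider an interval of directions $\theta$ for which the flight through $z$ joins two fixed obstacles, without tangencies or corners, and let $x(\theta)\in M$ be its initial point. As $\theta$ increases, $x(\theta)$ is a backward fan turning right and $Tx(\theta)$ is a fan turning right. For $\theta_1<\theta_2$ with $x_i=x(\theta_i)$ regular, (T2) therefore gives
$$h(x_1)<_+h(x_2)\quad\text{and}\quad h(x_2)<_-h(x_1).$$
By Lemma \ref{lem order}, $\Theta(z,\cdot)$ increases on this interval. Such intervals cover all but countably many directions, and $\Theta(z,\cdot)$ is continuous. So it is non-decreasing.

The degree does not depend on $z$, and we compute it at a generic point of $\partial Q$. The outgoing vectors at that point form a path in $M^*$ from $\{\varphi=-\frac\pi2\}$ to $\{\varphi=\frac\pi2\}$. So does its image under $h$, along which $\psi$ changes by some amount $\Delta$. Over the outgoing directions, $\Theta=\theta^+\circ h$ changes by $\Delta+\pi$. Over the incoming directions we run through the same path backwards, and $\Theta=\theta^-\circ h+\pi$ changes by $-\Delta+\pi$. The total is $2\pi$.
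\end{proof}

\begin{lemma}\label{lem derivative}
At almost every point $h$ is differentiable and $Dh$ preserves area. Moreover, $Dh$ sends $E^u$ and $E^s$, oriented by increasing $\psi$, to the corresponding oriented lines.
\end{lemma}
\begin{proof}
Near a regular point, parametrize flights by slope and intercept. The flights through a given point $z$ then form a straight line, and the directions of these lines fill an open cone. By Lemma \ref{lem monotone}, the function $\theta^+\circ h$ is monotone in each of two suitable linear coordinates. Such a function is differentiable almost everywhere \cite{CC}. By time reversal the same holds for $\theta^-\circ h$, and hence for $h$. Since $h$ is a measure preserving homeomorphism, $Dh$ preserves area almost everywhere.

A local unstable manifold consists of the nearby points with a given past, so $h$ sends it to another one. Both are fans, and almost every local unstable manifold avoids the countable set $Z$. By (T2) and Lemma \ref{lem order}, $h$ preserves its orientation. The same applies to stable manifolds.
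\end{proof}

\begin{proof}[Proof of Proposition \ref{prop rigidity}]
Exchanging the tables if necessary, assume that $\area(Q')\le\area(Q)$.

For almost every $x$ and for $t\in\R$, let $\xi_t\in T_xM$ be the infinitesimal beam which focuses at time $t$ and has unit angular opening there. Choose the signs so that $\xi_t$ is continuous in $t$ and $d\theta^+(\xi_0)=1$. We use three elementary properties of these vectors.
\begin{itemize}
\item As $t$ runs through $\R$, the line $\R\xi_t$ runs monotonically from $E^u$ to $E^s$ through the open arc of lines which contains $\{d\psi=0\}$.
\item We have $|\omega(\xi_t,\partial_t\xi_t)|=1$. Indeed, along a flight $\omega$ is the standard area form in transverse displacement and angle, and in these coordinates $\xi_t=\pm(-t,1)$.
\item By \eqref{eq expansion}, the angular opening of $\xi_t$ is at least $1$ along every flight.
\end{itemize}
By the first property and Lemma \ref{lem derivative}, we can write
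$$Dh(\xi_t)=\lambda(x,t)\,\xi'_{\sigma(x,t)}$$
with $\sigma(x,\cdot)$ continuous, increasing and piecewise smooth. The second property gives $\partial_t\sigma=\lambda^{-2}$. For $0<t<\tau(x)$, the angular opening of $Dh(\xi_t)$ along the flight leaving $h(x)$ is $\partial_\theta\Theta$. The third property thus gives $|\lambda|\le\partial_\theta\Theta$, and so
\begin{equation}\label{eq pointwise}
\partial_t\sigma\ge(\partial_\theta\Theta)^{-2}\quad\text{for }0<t<\tau(x).
\end{equation}
Since $h$ is a conjugacy, we have
$$\int_0^{\tau(x)}\partial_t\sigma\,dt=\tau'(h(x))+\sigma(Tx,0)-\sigma(x,0).$$
The coboundary on the right is bounded below by the integrable function $-\tau'\circ h$. By the ergodic theorem and recurrence, its integral is zero. We now integrate, applying \eqref{eq santalo} in both tables, and obtain
$$2\pi\area(Q')=\int_M\int_0^{\tau(x)}\partial_t\sigma\,dt\,d\omega\ge\int_Q\int_0^{2\pi}(\partial_\theta\Theta)^{-2}\,d\theta\,dz\ge2\pi\area(Q).$$
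The last step is Jensen's inequality, since $\int_0^{2\pi}\partial_\theta\Theta\,d\theta\le2\pi$ by Lemma \ref{lem monotone}.

So equality holds, and $\partial_\theta\Theta=1$ almost everywhere. A monotone circle map of degree one with this derivative is a rotation. Hence $\Theta(z,\theta)-\theta$ depends only on $z$. It is also constant along flights, so it is constant. After rotating $Q'$ we have $\Theta=\theta$.

Now $h$ preserves $\theta^+$ and $\theta^-$, and hence $\varphi$ and $\psi$. Since it preserves $\omega$, corresponding obstacles have the same curvature as a function of $\psi$. Thus the obstacle of $Q'$ corresponding to $A$ is a translate $A+v_A$. If a flight from $A$ to $B$ is played, then $v_B-v_A$ is parallel to an open set of directions, and so $v_A=v_B$. Any two obstacles are joined by a chain of flights. We conclude that $Q'$ is a translate of $Q$.
\end{proof}

\section{A ruler in the corridor}\label{sec ruler}
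In this section $Q$ and $Q'$ are Sinai tables with the same repertoire, and $Q$ has a corridor. We show that they are isomelodic and have the same tangencies.

\subsection{Long flights}
Make the corridor horizontal, and let $e$ be a primitive lattice vector pointing along it to the right. Let $\dots,A_{-1},A_0,A_1,\dots$ be the obstacles touching its lower boundary, listed from left to right. Let $P$ be an obstacle touching the upper boundary, and set $P_n=P-ne$. We recall the elementary geometry of flights across a corridor; compare with \cite[\S4.10]{CM}.
\begin{itemize}
\item[(L1)] A fan with $R$ bounded, which leaves one boundary at angles $\asymp1/m$, hits the obstacles along the other boundary one after the other. The flights have length $\asymp m$, and each obstacle is hit for an interval of angles of length $\asymp m^{-2}$.
\item[(L2)] As the angle runs through such an interval, the point of impact runs from a tangency to the edge of the shadow of the neighboring obstacle, which lies at depth $\asymp1/m$. So the reflected rays cross the corridor again at all angles in an interval $(0,cm^{-1/2})$.
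\item[(L3)] At a collision between two crossings of lengths $m$ and $\bar m$ we have $\cos\varphi\asymp1/m+1/\bar m$.
\end{itemize}

\begin{lemma}\label{lem same corridor}
After applying an isometry to $Q'$, the obstacles of $Q'$ labeled $A_i$ and $P_n$ are arranged along a horizontal corridor in the same way as in $Q$.
\end{lemma}
\begin{proof}
Make the lattice vector $e'$ corresponding to $e$ point to the right. The motif $(P_n,A_0)$ is played for all large $n$. In $Q'$ it is realized by long flights whose slopes are non-zero and tend to zero. After a reflection, infinitely many of them descend. Modulo $e'$, these flights accumulate on every point of a closed horizontal strip, which therefore meets the interior of no obstacle. The obstacle $A_0$ touches this strip from below and $P$ touches it from above. The strip has positive width, because flights close to a line which is touched periodically from both sides have bounded length. So its interior is a corridor.

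In either table, an obstacle $B$ touches the lower boundary if and only if $(P_n,B)$ is played for all large $n$. The right neighbor of $B$ is the only obstacle $\bar B$ such that $(P_n,B,\bar B)$ is played for all large $n$. Both conditions depend only on the repertoire.
\end{proof}

\subsection{The ruler}
We make the following construction in both tables. For small $\alpha>0$, consider the line which descends to the right at angle $\alpha$ and is tangent to $A_{-1}$ from above. It hits $A_0$ at depth $\asymp\alpha$. Let $x(\alpha)\in M$ be the reflected vector. Its angle with the corridor is $\asymp\sqrt\alpha$, and so is $\cos\varphi(x(\alpha))$.

Followed backwards, the tangent lines form a fan which crosses the corridor. By (L1), they come from $P_n$ for $\alpha$ in an interval $I(n)$ with $\alpha\asymp1/n$ and $|I(n)|\asymp n^{-2}$. Let $I(n,j)\subset I(n)$ be the closure of the interval on which the collision before $P_n$ is with $A_{-j}$. We call these intervals {\em cells}.

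Fix a large constant $K$, and let $J_n$ be the set of those $j$ for which, in $Q$, the obstacle $A_{-j}$ lies between $K\sqrt n$ and $2K\sqrt n$ periods to the left of $P_n$. By (L2), the cells with $j\in J_n$ are non-empty and consecutive in both tables. By (L3) and \eqref{eq expansion}, the reflection at $P_n$ expands them by a factor $\asymp n^{3/2}$. So (L1) gives
\begin{equation}\label{eq cells}
\#J_n\asymp n^{1/2}\quad\text{and}\quad|I(n,j)|\asymp|I'(n,j)|\asymp n^{-5/2}\quad\text{for }j\in J_n.
\end{equation}
The cells are the marks of our ruler. They are defined by the past, but the tangency ties the past to the future in a way which the repertoire can see.

\begin{lemma}\label{lem ruler}
Let $n$ be large and $j\in J_n$. Suppose that $\alpha$ is an interior point of $I(n,j)$ and that $x(\alpha)$ has no tangency in its future. Then its future $u$ is a future code of $x'(\alpha')$ for some $\alpha'\in I'(n,j)$. The same holds with the tables exchanged.
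\end{lemma}
\begin{proof}
We use twice the following observation. Suppose that a backward fan leaves $A_0$, passes above $A_{-1}$, is reflected by $P_n$ and then hits $A_{-i}$. As its rays become less steep, their impact on $P_n$ moves towards the tangency, the reflected rays become less steep, and $i$ increases in steps of one.

We claim that the first two of the three sequences
\begin{equation}\label{eq three words}
(A_{-j},P_n,A_0,u),\qquad(A_{-j},P_n,A_{-1},A_0,u),\qquad(A_{-j-1},P_n,A_0,u)
\end{equation}
are admissible and that the third is not. For the first two, move the tangent line slightly away from $A_{-1}$ or slightly into it. Suppose that the third is admissible, and let $y\in M$ be a corresponding limit point on $A_0$. Then $y\ne x(\alpha)$, since $\alpha$ is interior to its cell. For large $n$, both points are close to the vector which runs along the corridor at the top of $A_0$. By Lemma \ref{lem interpolation} they are joined by a backward fan. The backward ray of $y$ does not enter $A_{-1}$, so it lies above the tangent ray and is steeper. By the observation, after its reflection at $P_n$ it enters some $A_{-i}$ with $i\le j$. This is a contradiction, and the claim follows.

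The claim only involves the repertoire, so it also holds in $Q'$. Let $y_1,y_2\in M'$ be limit points on $A_0$ corresponding to the first two sequences in \eqref{eq three words}. They are close to each other for the same reason as before. So they coincide, or they are joined by a backward fan of points with future code $u$. The backward ray of $y_1$ does not enter $A_{-1}$, while that of $y_2$ meets $A_{-1}$. Hence some point $y_0$ between them has its backward ray tangent to $A_{-1}$, and the rays become less steep as we move from $y_1$ to $y_0$.

Suppose that during this motion the rays reflected by $P_n$ stop meeting $A_{-j}$. Then an intermediate point is preceded by $A_{-j-1}$ and $P_n$, without tangencies. This is an open condition, so the third sequence in \eqref{eq three words} would be admissible. As it is not, we have $y_0=x'(\alpha')$ with $\alpha'\in I'(n,j)$.
\end{proof}

\subsection{Leaving the corridor}
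Let $U_n$ be the union of the cells $I(n,j)$ with $j\in J_n$. The curve $x(U_n)$ is too short, compared with its number of cells, for Lemma \ref{lem stretch} to be useful. The next few crossings of the corridor repair this.

\begin{lemma}\label{lem cascade}
Fix $r\ge1$. There are arbitrarily large $n$ such that
$$W_n=T^{r-1}x(U_n)\quad\text{and}\quad W'_n=T'^{\,r-1}x'(U'_n)$$
are smooth unstable curves of length $\asymp n^{-3/2^r}$, each meeting at most two homogeneity strips. The image of each cell takes up a proportion $\asymp n^{-1/2}$ of its curve. The constants depend on $r$ but not on $n$.
\end{lemma}
\begin{proof}
Start in $Q$ with $\alpha\in[\frac1{2N},\frac1N]$ for large $N$. By (L1), we can restrict to a subinterval on which the rays $x(\alpha)$ sweep the whole visible part of one obstacle, after flights of length $m_1\asymp\sqrt N$. By (L1) and (L2), we can then restrict to a subinterval on which the reflected rays do the same after flights of length $m_2\asymp\sqrt{m_1}$. Continue up to $m_r\asymp N^{1/2^r}$.

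By \eqref{eq expansion} and (L3), the reflection at $A_0$ expands by $\asymp m_1$, and the reflection between the $i$-th and the $(i+1)$-st crossing expands by $\asymp m_im_{i+1}$. Since
$$N^{-2}m_1\asymp m_1^{-3}\quad\text{and}\quad m_i^{-3}\cdot m_im_{i+1}\asymp m_{i+1}^{-3},$$
the total expansion before the $r$-th crossing is $\asymp N^2m_r^{-3}$. At that moment our fan has opening $\asymp m_r^{-2}$. So the final interval of parameters has length $\asymp m_rN^{-2}$, and its interior contains some $I(n)$ with $n\asymp N$.

By Lemma \ref{lem ruler} with the tables exchanged, all but countably many points of $x'(U'_n)$ begin with the same $r$ letters. A fan which is cut by a tangency changes its letters, so $x'(U'_n)$ is not cut during these steps. Its crossings also have lengths $\asymp m_i$, and hence the same computation of the expansion applies in $Q'$. The claims about lengths now follow from \eqref{eq cells}. Finally, on $W_n$ and $W'_n$ we have $\cos\varphi\asymp1/m_r$. The strips there have width $\asymp m_r^{-3/2}$, which is much more than $m_r^{-3}$.
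\end{proof}

We now fix the constants. Choose $b$ larger than the constants $b_0$ of (S3) for both tables. Let $b'$ be given by Lemma \ref{lem stretch} for both tables and for the parameter $b+1$. Choose $r$ with $3b'/2^r<1/4$. From now on $n\to\infty$ along the values provided by Lemma \ref{lem cascade}, and
$$m=\lceil b\log(1/|W_n|)\rceil.$$
We also call cells the images of the cells in $W_n$ and $W'_n$. By Lemma \ref{lem stretch} and (S2), all but a proportion $o(1)$ of the points of $W_n$ are expanded under $T^m$ by at most $n^{1/4}$, and land at distance at least $n^{-1/8}$ from the ends of their component. Cells have length $O(n^{-1/2})$. We obtain the following in both tables:
\begin{quote}
$(*)$ {\em For all but a proportion $o(1)$ of the indices $j\in J_n$, the $m$-th iterate maps the $j$-th cell smoothly onto a curve of length $O(n^{-1/4})$.}
\end{quote}

\begin{prop}\label{prop isomelodic}
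The tables $Q$ and $Q'$ are isomelodic.
\end{prop}
\begin{proof}
Fix a motif $w$ with $l$ letters. The set of points with a tangency within $l$ collisions is closed and has measure zero. So, by (S3) and $(*)$, for all but a proportion $o(1)$ of the indices $j$, the first $m+l$ letters of the code are constant on the $j$-th cell of $W_n$ and on the $j$-th cell of $W'_n$. By Lemma \ref{lem ruler}, these two constant words are equal.

Let $q_n$ be the proportion of indices for which this common word reads a translate of $w$ from time $m$ on. By (S3) and Lemma \ref{lem cascade} there is $C$, independent of $w$, such that
$$C^{-1}\,\ff'(w)\le\liminf q_n\le\limsup q_n\le C\,\ff(w).$$
The claim follows from Lemma \ref{lem ac}.
\end{proof}

\subsection{Hearing tangencies}
A trajectory with exactly one tangency has two codes. One of them, $\ba$, lists the tangency, and the other, $\ba^\flat$, omits it.

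\begin{prop}\label{prop tangency}
The sequences $\ba$ and $\ba^\flat$ are codes of a single trajectory of $Q'$. The omitted letter is a tangency of that trajectory, and the obstacle lies on the same side, left or right, as in $Q$.
\end{prop}
\begin{proof}
Let the trajectory in $Q$ leave an obstacle at the point $y\in M$, touch the obstacle $G$, and then hit $B$. Base both codes at $y$, so that their futures are $(G,B,\dots)$ and $(B,\dots)$. Among trajectories with one tangency both codes vary continuously, and the conclusion is a closed condition. By (S1) we may therefore assume that the future contains arbitrarily long flights.

By (S2) and Lemma \ref{lem stretch}, there are components $V_n$ of $T^mW_n$ whose lengths are bounded below and which meet the image of each cell in an arc of length $o(1)$. Along a subsequence they converge to an unstable curve $V$. Near $y$, the points whose flight is tangent to $G$ form a stable curve. By (S4), some $T^sV$ crosses this curve as close to $y$ as we like.

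Fix $t$. It follows that, for suitable $s$ and large $n$, there are five consecutive cells of $W_n$ with the following properties. The map $T^{m+s}$ is smooth on their union. The image of the middle cell contains a point whose flight is tangent to $G$. All codes of all points of the image of the union agree with $\ba$ or with $\ba^\flat$ in the window $[-t,t]$, up to one translation by the lattice. In particular only one of the two words occurs on the first cell, and only the other one occurs on the last.

By Lemma \ref{lem ruler} with the tables exchanged, the same statements about words hold for all but countably many points of the corresponding five cells of $W'_n$. So $T'^{\,m+s}$ is smooth on their union. The image is a fan, and by Lemma \ref{lem same corridor} it turns the same way as its counterpart in $Q$. Since it is connected, it contains a point at which the word of the first cell gives way to the word of the last cell. This point has a code agreeing with $\ba$ on $[-t,t]$, and another agreeing with $\ba^\flat$. Letting $t\to\infty$ and using \eqref{eq cylinders}, we get $p'(\ba)=p'(\ba^\flat)$.

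We have to check that the two codes are aligned along this trajectory in the expected way. Let $t_i$ be the time of the $(i+1)$-st letter of $\ba$, and let $t_i^\flat$ be the time of the $i$-th letter of $\ba^\flat$. For $i\ge1$ these letters name the same obstacle, and \eqref{eq cylinders} implies that $t_i-t_i^\flat$ is bounded. A straight flight meets an obstacle only once. So, if the flight following these letters is long enough, then $t_i=t_i^\flat$. For the same reason $t_i=t_i^\flat$ implies $t_{i-1}=t_{i-1}^\flat$ when $i\ge2$. We conclude that $t_1=t_1^\flat$. Thus the contact with $G$ lies inside the first flight of $\ba^\flat$, and it is a tangency.

Finally, a nearby fan turning left passes from $B$ to $G$ if $G$ is on the left, and from $G$ to $B$ if $G$ is on the right. Our two fans turn the same way and make the same transition, so the sides agree.
\end{proof}

\section{Proofs of Theorem \ref{thm sinai} and Theorem \ref{thm pinball}}\label{sec sinai}

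\begin{named}{Theorem \ref{thm sinai}}
If a Sinai table $Q$ has infinite horizon, then every Sinai table with the same repertoire is similar to $Q$.
\end{named}
\begin{proof}
Place the second table $Q'$ as in Lemma \ref{lem same corridor}. By Propositions \ref{prop rigidity} and \ref{prop isomelodic}, it suffices to show that the tables are in tune. Everything in Section \ref{sec ruler} applies with their roles exchanged, so we only discuss one direction.

We start with (T1). By Proposition \ref{prop tangency}, both $h$ and $\Theta$ extend continuously to the trajectories with one tangency. Consider next any trajectory which does not run along the closure of a corridor, and take a small disc transverse to it. There is $K$ such that the letters with $|i|\le n$ of any of its codes span at most $Kn$ of its contacts with obstacles. For each of these contacts which is tangential, the nearby trajectories with a corresponding tangency form a single arc through the center of the disc. Double tangencies with a given finite itinerary are isolated. So, if the disc is small enough, these arcs cut it into at most $2Kn$ sectors. This count is Bunimovich's linear complexity bound.

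On each sector the letters with $|i|\le n$ are constant, so by \eqref{eq cylinders} the oscillations of $h$ and $\Theta$ on it are at most $C\vartheta^n$. Both are continuous across all but countably many points of each arc. Their oscillation on the whole disc is thus $O(n\vartheta^n)$, and they extend continuously to its center. For $h$ at a point of $S$ we use the half of the disc which hits the obstacle.

Consider finally a vector which runs along the closure of a corridor, parallel to a lattice vector $v$. Every nearby regular trajectory makes a very long flight, almost parallel to $v$, within a bounded number of collisions. The corresponding flight in $Q'$ is very long and almost parallel to the corresponding lattice vector $v'$. The boundedly many collisions next to such a flight are almost tangential. So $\Theta$ converges to the direction of $v'$.

We have extended $\Theta$ everywhere, and we have extended $h$ to a continuous map $M^*\to M'^*$ such that every code of $x$ is a code of $h(x)$. Exchanging the tables gives its inverse. It preserves the sets $\{\varphi=\pm\frac\pi2\}$ by Proposition \ref{prop tangency}. It also preserves the regular points, since these are the points outside of $S$ with a single code. This proves (T1).

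For (T2), take a fan avoiding $Z$, and let $i$ be the first index such that the $(i+1)$-st letter is not constant along it. Lift its image under $h$ to one wall of $Q'$. The first $i$ flights of the lifted trajectories vary continuously, so they end on fixed walls. The next wall can only change where the $(i+1)$-st letter changes. This happens at finitely many points, each with exactly one tangency. By Proposition \ref{prop tangency}, at each of them the wall jumps in the same direction in $Q'$ as it does in $Q$. The proof of Lemma \ref{lem order} therefore applies to the image path, and it gives (T2).
\end{proof}

\begin{named}{Theorem \ref{thm pinball}}
Two pinball tables with the same repertoire are similar.
\end{named}
\begin{proof}
Unfold each table under the group generated by the reflections in its four sides. The labels identify the two groups, and with them their translation lattices and the copies of the obstacles. We obtain two Sinai tables with the same labels. Both have infinite horizon, because the line containing a side meets no obstacle.

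A motif of the pinball table which begins and ends with an obstacle determines a motif of the unfolded table, once we choose a copy of its first obstacle. Every played motif of the unfolded table arises in this way, since a trajectory can be perturbed to avoid the corners. So the two Sinai tables have the same repertoire, and Theorem \ref{thm sinai} gives a similarity $F$ between them. Let $g$ and $g'$ be the reflections in corresponding sides. The isometries $FgF^{-1}$ and $g'$ permute the obstacles in the same way, and hence they are equal. Thus $F$ maps the first rectangle to the second.
\end{proof}

\section{Proof of Theorem \ref{thm polygon}}\label{sec polygon}
Let $Q$ and $Q'$ be curved polygons with the same repertoire. After reflecting $Q'$, we may assume that the labels run around both tables in the same direction. The orders $<_+$ and $<_-$ are then determined by the labels. In particular they make sense for admissible sequences with the same $0$-th letter, and they are the same in both tables. As in \cite{DELS}, the singular trajectories are recognized as extreme elements.

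\begin{lemma}\label{lem extreme}
Let $\ba$ be admissible. We have $\varphi(p(\ba))=\frac\pi2$ if and only if there is no admissible $\bb$ with $\ba<_+\bb$ and $\bb<_-\ba$. The point $p(\ba)$ lies at the end of its side where $\psi$ is largest if and only if there is no admissible $\bb$ with $\ba<_+\bb$ and $\ba<_-\bb$.
\end{lemma}
\begin{proof}
Let $x_n$ be regular points whose melodies tend to $\ba$. If $\ba<_+\bb$ and $\bb<_-\ba$, fix a regular point $y$ whose melody is close to $\bb$. For large $n$, Lemma \ref{lem order} gives $\varphi(x_n)<\varphi(y)<\frac\pi2$.

Conversely, suppose that $\varphi(p(\ba))<\frac\pi2$. We obtain regular points $y_n$ by increasing the coordinate $\varphi$ of $x_n$ by amounts which are bounded below. The segment from $x_n$ to $y_n$ is a fan turning left and a backward fan turning right. So $x_n<_+y_n$ and $y_n<_-x_n$. By \eqref{eq expansion}, both inequalities are decided within a bounded number of letters. Any limit of the melodies of the $y_n$ is thus a suitable $\bb$.

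The second statement is proved in the same way, with $\psi$ in place of $\varphi$.
\end{proof}

There are symmetric statements for $\varphi=-\frac\pi2$ and for the other end of a side. So a letter of an admissible sequence is a tangency, or occurs at a given corner, in $Q$ if and only if the same is true in $Q'$.

\begin{lemma}\label{lem polygon tune}
The tables $Q$ and $Q'$ are in tune.
\end{lemma}
\begin{proof}
Take a vector which is not based at a corner. Follow its trajectory in both directions, forever or until it reaches a corner. Define its {\em reduced word} to be the list of its transversal collisions, together with the names of the terminal corners if there are any. The reduced word determines the trajectory. Indeed, two trajectories with the same reduced word are joined by a fan in one direction of time. They can then neither follow the same infinite word nor arrive at the same corner in that direction.

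By Lemma \ref{lem extreme}, the reduced word is obtained from any code by a rule which is the same in both tables. So all codes of our vector determine the same trajectory of $Q'$, up to its terminal corners. The space of admissible sequences is compact. It follows that $h$ and $\Theta$ extend continuously, and by symmetry $h$ is a homeomorphism $M^*\to M'^*$. By Lemma \ref{lem extreme} it preserves the sets $\{\varphi=\pm\frac\pi2\}$ and the regular points. This is (T1). Condition (T2) follows from Lemma \ref{lem order}, because the orders are determined by the labels.
\end{proof}

\begin{named}{Theorem \ref{thm polygon}}
If some angle of a curved polygon $Q$ is an irrational multiple of $\pi$, then every curved polygon with the same repertoire is similar to $Q$.
\end{named}
\begin{proof}
Let $\gamma$ be the angle in question, and let $\gamma'$ be the corresponding angle of $Q'$. Parametrize the rays leaving the corner by their angle $t\in[0,\gamma]$ with one of the sides. All but countably many of these rays have no tangency and no corner in their future. For such $t$, denote the future by $u(t)$.

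Let $f\colon\R/2\gamma\Z\to[0,\gamma]$ be the folding map, which identifies $t$ with $-t$. A ball which arrives close to the reversed ray $t$ bounces a bounded number of times near the corner. Unfolding the wedge shows that, in the limit, it leaves along the ray $f(t+\pi)$ or the ray $f(t-\pi)$, depending on which side it hits first. For all but countably many $t$ we thus obtain two admissible sequences. Each consists of the reverse of $u(t)$, a block of letters at the corner, and $u(f(t\pm\pi))$.

By Lemma \ref{lem extreme}, the same blocks occur at the corresponding corner of $Q'$. Hence $u(t)$ is the future of a ray $H(t)\in[0,\gamma']$ leaving that corner, and
\begin{equation}\label{eq corner}
H(f(t\pm\pi))=f'(H(t)\pm\pi).
\end{equation}
By Lemma \ref{lem order}, the map $H$ is increasing. By symmetry its image misses only countably many points. So it extends to a homeomorphism $[0,\gamma]\to[0,\gamma']$.

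The maps $t\mapsto f(t\pm\pi)$ and $t\mapsto f'(t\pm\pi)$ are local isometries outside of finite sets. By \eqref{eq corner}, the pull-back under $H$ of Lebesgue measure is preserved by each branch of the former. It therefore lifts to a measure on $\R/2\gamma\Z$ which is invariant under rotation by $\pi$. This rotation is irrational, so the measure is a multiple of Lebesgue measure. In other words, $H$ is linear, and in particular it preserves sets of measure zero.

After one reflection, the rays leaving a corner form finitely many unstable curves. By (S1), there is thus some $t$ such that the rays $t$ and $H(t)$ are both random. They have the same future, so $Q$ and $Q'$ are isomelodic by Lemma \ref{lem ac}. They are in tune by Lemma \ref{lem polygon tune}, and Proposition \ref{prop rigidity} concludes the proof.
\end{proof}

\end{document}
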